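\documentclass[11pt,fleqn]{article}
\usepackage[paper=a4paper,margin=2.7cm]{geometry}
\usepackage[small]{titlesec}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\swapnumbers
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand\CC{\mathbb C}
\newcommand\ZZ{\mathbb Z}
\newcommand\so{\mathfrak{so}}
\newcommand\gl{\mathfrak{gl}}
\newcommand\m{\mathfrak m}
\newcommand\n{\mathfrak n}
\newcommand\p{\mathfrak p}
\newcommand\E{\mathfrak E}
\newcommand\A{\mathcal A}
\newcommand\D{\mathcal D}
\newcommand\F{\mathcal F}
\newcommand\I{\mathcal I}
\newcommand\LL{\mathcal L}
\newcommand\OO{\mathcal O}
\newcommand\V{\mathcal V}
\newcommand\W{\mathcal W}
\newcommand\bW{\mathbf W}
\newcommand\TT{\mathsf T}
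\newcommand\sS{\mathsf S}
\newcommand\ev{\mathrm{ev}}
\newcommand\odd{\mathrm{odd}}
\newcommand\ot{\otimes}
\newcommand\half{\tfrac12}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Frac{Frac}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\Irr{Irr}

\title{The characters of simple Gelfand-Tsetlin modules over $\so(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a formula of Kazhdan-Lusztig type for the characters of all simple
Gelfand-Tsetlin modules over $\so(n,\CC)$, with no integrality or regularity
hypothesis. Each block determines a reductive group and a symplectic
representation, which in general has no invariant Lagrangian. The simple
modules of the block correspond to certain simple equivariant holonomic modules
over the Weyl algebra of this representation, and their Gelfand-Tsetlin
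multiplicities are the multiplicities in the decomposition theorem. The
cohomological grading records the Jordan form of a sum of Casimir elements. The
proof rests on a rigidity theorem: a block is determined by its symmetries and
its behavior at $1$-singular tableaux.
\end{abstract}

\section{Introduction}
In 1950 I. Gelfand and M. Tsetlin found bases of tableaux for the finite
dimensional simple modules over $\gl(n,\CC)$ \cite{GT1} and over $\so(n,\CC)$
\cite{GT2}. These bases diagonalize a commutative subalgebra $\Gamma$ of the
enveloping algebra, and Yu. Drozd, V. Futorny and S. Ovsienko \cite{DFO}
proposed to study all modules on which $\Gamma$ acts locally finitely. The
difficulty lies in the singular tableaux, where the classical formulas have
poles. For $\gl(n,\CC)$ the $1$-singular case was solved by Futorny, D.
Grantcharov and L. E. Ram\'\i rez \cite{FGR}. P. Zadunaisky \cite{Zad} obtained
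their modules as fibers of a lattice in the generic family, and arbitrary
singularities were treated soon afterwards \cite{RZ,EMV}. The question behind
these constructions is to determine the characters of the simple modules. For
$\gl(n,\CC)$ it was answered by J. Kamnitzer, P. Tingley, B. Webster, A. Weekes
and O. Yacobi, and by T. Silverthorne and Webster \cite{KTWWY,Web,SW}, in terms
of perverse sheaves on spaces of quiver representations.

Much less is known for $\so(n,\CC)$. Generic modules were constructed by V.
Mazorchuk \cite{Maz}, and with rational coefficients by J. Disch \cite{Dis}. The
solution for $\gl(n,\CC)$ uses that its enveloping algebra is a Coulomb branch
of cotangent type in the sense of \cite{BFN}. The orthogonal formulas are
instead governed by an orthosymplectic quiver. Its symplectic representation is
not a cotangent space, so there is no space of representations on which to take
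perverse sheaves. Coulomb branches of this kind were defined in \cite{BDFRT},
and quantized for orthosymplectic quivers by Y. Shen, C. Su and R. Xiong
\cite{SSX}. Weight modules over the related shifted twisted Yangians are
described in \cite{SSoX} for quivers with an involution that fixes no vertex,
which excludes the present case. We know of no earlier character formula for
singular modules over $\so(n,\CC)$. In this article we prove one for every $n$
and every simple module.

We now describe the result. To a tableau $v$ we attach a reductive group $G$ and
a symplectic representation $M$, with Weyl algebra $\W$. Each tableau $\eta$ in
the block of $v$ gives a parabolic subgroup $P_\eta$ and a $P_\eta$-stable
Lagrangian $L_\eta\subset M$. Inducing $\W/\W L_\eta$ from $P_\eta$ to $G$
produces a complex $\I_\eta$ of equivariant holonomic $\W$-modules. Our main
result, Theorem \ref{T:main}, gives a bijection $\LL\mapsto Y_\LL$ from the
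simple constituents of these complexes to the simple modules of the block, such
that
\[
 \sum_{J}\frac{t^{|J|}-t^{-|J|}}{t-t^{-1}}
 =\sum_{j\in\ZZ}\,[H^j(\I_\eta):\LL]\,t^j .
\]
Here $J$ runs over the Jordan blocks of the sum of the Casimir elements of
$\so(2),\dots,\so(n-1)$ on the $\eta$-weight space of $Y_\LL$, and $|J|$ is the
size of $J$. At $t=1$ this is the character formula. Theorem \ref{T:stalks}
computes the composition multiplicities of a flat limit of the generic family as
local cohomology of the modules $\LL$, as in the Kazhdan-Lusztig conjecture.
Corollary \ref{C:jordan} gives the size of the largest Jordan block by counting
hyperplanes. The multiplicities above are defined geometrically, and we do not
prove a combinatorial recursion for them.

The proof compares two algebras of matrices with power series entries, one coming
from the enveloping algebra and one an Ext algebra. Both are reflexive, hence
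determined in codimension one. There the first is computed with Zadunaisky's
lattice, and the second is given by the equivariant cohomology of $\mathbb P^1$.
Theorem \ref{T:rigid} shows that the local identifications can be glued. Several
ingredients are borrowed. Reduction to codimension one is used for Coulomb
branches in \cite{BFN}, and the use of two polarizations, one for each parity of
rows, appears in \cite{SSX}. The passage from an Ext algebra to its simple
modules follows \cite[Chapter 8]{CG} and \cite{Web}. Graded multiplicities are
related to Jordan filtrations in H. Nakajima's work on quantum affine algebras
\cite{Nak}. Our holonomic modules may be irregular, so we use T. Mochizuki's form
of the decomposition theorem \cite{Moc}.

\section{Gelfand-Tsetlin Tableaux}
Fix $n\geq3$. Put $\Sigma_k=\{(k,i)\mid 1\leq i\leq\lfloor k/2\rfloor\}$ and
$\Sigma=\Sigma_2\cup\dots\cup\Sigma_n$. A \emph{tableau} is a point of
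$\mathfrak t=\CC^\Sigma$, and its $k$-th row consists of the entries indexed by
$\Sigma_k$. We write $\lambda_a$ for the coordinates and $\delta^a$ for the unit
vectors. Indices may carry a sign, with $\lambda_{-a}=-\lambda_a$ and
$\delta^{-a}=-\delta^a$. Let $\ZZ_0^\Sigma$ be the lattice of integral tableaux
with zero $n$-th row. The Weyl group $W^{(k)}$ of $\so(k,\CC)$ acts on the $k$-th
row by signed permutations, with an even number of sign changes if $k$ is even.
Set $W=W^{(2)}\times\dots\times W^{(n-1)}$.

\begin{Definition}
A \emph{root} is a linear form $\pm\lambda_a\pm\lambda_{a'}$ with $a\neq a'$ in
the same row $k<n$, or a form $\pm2\lambda_a$ with $a$ in an odd row $k<n$. A
\emph{link} is a form $\pm\lambda_a\pm\lambda_b$ with $a$ and $b$ in consecutive
rows. For a tableau $v$ we set
\begin{align*}
\Xi&=v+\ZZ_0^\Sigma, &\Delta&=\{\text{roots }\alpha\mid\alpha(v)\in\ZZ\},\\
\bW&=\{w\in W\mid wv\in\Xi\}, &\Psi&=\{\text{links }\chi\mid\chi(v)\in\half+\ZZ\}.
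\end{align*}
We call $v$ \emph{$1$-singular} if $\Delta$ consists of a single pair $\pm\alpha$.
\end{Definition}

From now on $v$ is an arbitrary fixed tableau. The group $\bW$ acts on $\Xi$, and
the letter $o$ always denotes an orbit. The reflections in $\bW$ are the
$s_\alpha$ with $\alpha\in\Delta$; they generate a normal subgroup $\bW^\circ$.
The stabilizer $W_\eta\subset W$ of $\eta\in\Xi$ is generated by reflections and
lies in $\bW^\circ$. We will use two elementary facts. No link is proportional to
a root. For $\ell\in\Delta\cup\Psi$, any two points of
$\{\eta\in\Xi\mid\ell(\eta)>0\}$ are joined inside this set by steps $\delta^a$.

These data come from a group. Let $E_k=\CC^{2\lfloor k/2\rfloor}$, with a
nondegenerate symmetric form for $k$ even and a symplectic form for $k$ odd. Let
$\widetilde G$ be the product of the groups $SO(E_k)$ or $Sp(E_k)$ for $k<n$ and
of a maximal torus of the corresponding group for $k=n$. It has a maximal torus
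$\TT$ with Lie algebra $\mathfrak t$, and it acts on the symplectic space
$\bigoplus_{k=2}^{n-1}E_k\ot E_{k+1}$.

\begin{Definition}
Let $g=\exp(2\pi\mathrm i v)\in\TT$. We denote by $G$ the centralizer of $g$ in
$\widetilde G$, and by $M$ the $(-1)$-eigenspace of $g$ in
$\bigoplus_kE_k\ot E_{k+1}$. For $\eta\in\Xi$, let $P_\eta\subset G^\circ$ be the
parabolic subgroup containing $\TT$ with roots
$\{\alpha\in\Delta\mid\alpha(\eta)\geq0\}$, and let $L_\eta\subset M$ be the sum
of the weight spaces with $\chi(\eta)>0$.
\end{Definition}

The roots of $G$ form the set $\Delta$, and $N_G(\TT)/\TT=\bW$. The weights of the
symplectic representation $M$ form the set $\Psi$, each with multiplicity one, and
$L_\eta$ is a $P_\eta$-stable Lagrangian. Both $G$ and $\bW$ are products over the
rows, and we write $\bW=\bW_\ev\times\bW_\odd$. Centralizers of semisimple
elements are connected in $Sp(E_k)$ and have at most two components in $SO(E_k)$.
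Hence $G/G^\circ=\bW/\bW^\circ$ is a product of groups of order at most two, one
for each even row.

\section{Gelfand-Tsetlin modules}
Let $U=U(\so(n,\CC))$, and let $\Gamma\subset U$ be generated by the centers of
the enveloping algebras of $\so(2,\CC)\subset\dots\subset\so(n,\CC)$. The
Harish-Chandra isomorphisms identify $\Gamma$ with
$\CC[\mathfrak t]^{W\times W^{(n)}}$, so a tableau $\eta$ defines a maximal ideal
$\m_\eta$. Two elements of $\Xi$ define the same ideal exactly when they lie in
the same $\bW$-orbit. The Casimir element $\Omega_k\in\Gamma$ corresponds to
$\sum_{a\in\Sigma_k}\lambda_a^2$, and we put $\Omega=\Omega_2+\dots+\Omega_{n-1}$.

\begin{Definition}
A $U$-module $Y$ is a \emph{Gelfand-Tsetlin module} if it is the sum of its
generalized eigenspaces $Y(\m)$ for the maximal ideals $\m\subset\Gamma$. It lies
in the \emph{block of $v$} if only the ideals $\m_\eta$ with $\eta\in\Xi$ occur.
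If $Y(\m_\eta)$ is finite dimensional and $\Omega$ has Jordan blocks of sizes
$d_1,\dots,d_r$ on it, the \emph{graded multiplicity} of $\eta$ in $Y$ is
\[
 m_Y(\eta;t)=\sum_{i=1}^r\bigl(t^{d_i-1}+t^{d_i-3}+\dots+t^{1-d_i}\bigr).
\]
\end{Definition}

\subsection{Irreducible representations of $\so(n,\CC)$}
Let $X_k$, for $1\leq k<n$, be the standard generator of $\so(n,\CC)$ that rotates
the coordinates $k$ and $k+1$. Notice that $X_1\in\Gamma$. For $2\leq k<n$ and
$a\in\pm\Sigma_k$, with $b$ running over $\Sigma_{k-1}\cup\Sigma_{k+1}$, set
\[
r_a=\prod_b\bigl(\lambda_b^2-(\lambda_a+\half)^2\bigr),\qquad
q_a=\epsilon_a\prod_{a'\in\Sigma_k,\ a'\neq\pm a}(\lambda_{a'}^2-\lambda_a^2).
\]
Here $\epsilon_a=2$ for $k$ even and $\epsilon_a=\lambda_a(2\lambda_a+1)$ for $k$
odd. Put $c_k=0$ for $k$ even, and
$c_k=\mathrm i\prod_b\lambda_b\big/\prod_{a\in\Sigma_k}(\lambda_a^2-\frac14)$ for
$k$ odd.

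A tableau is \emph{standard} if its rows are the $\rho$-shifted highest weights of
a chain of finite dimensional simple modules over
$\so(2,\CC),\dots,\so(n,\CC)$, each contained in the next. This amounts to an
integrality condition and the interlacing inequalities
$\lambda_{k+1,1}>\lambda_{k,1}>\lambda_{k+1,2}>\cdots$, with absolute values on the
last entries of even rows. We call a standard tableau \emph{deep} if its entries
and the gaps in these inequalities are all positive and large. Deep tableaux are
Zariski dense, however large we require the gaps to be. We only need the following
theorem at deep tableaux. The formulas can be found in \cite[\S2.1]{Dis}, at $q=1$.

\begin{Theorem}[\cite{GT2}]\label{T:GT}
Each finite dimensional simple $U$-module has a basis $T(\lambda)$, indexed by the
standard tableaux with a fixed $n$-th row, such that
$\gamma T(\lambda)=\gamma(\lambda)T(\lambda)$ for $\gamma\in\Gamma$ and
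\[
X_kT(\lambda)=\sum_{a\in\Sigma_k}\bigl(u_a(\lambda)T(\lambda+\delta^a)
 -u_a(\lambda-\delta^a)T(\lambda-\delta^a)\bigr)+c_k(\lambda)T(\lambda),
\]
where $u_a(\lambda)$ is the positive square root of
$r_a(\lambda)/\bigl(q_a(\lambda)q_{-a}(\lambda+\delta^a)\bigr)$.
\end{Theorem}

\subsection{Generic Gelfand-Tsetlin modules}
We need two rational forms of these formulas, the \emph{even form} and the
\emph{odd form}. Choose a parity. If $k$ has this parity, put
$p_a=-\mathrm i\prod_b(\lambda_b+\lambda_a+\half)$ for all $a\in\pm\Sigma_k$.
Otherwise put $p_a=-r_a$ and $p_{-a}=1$ for $a\in\Sigma_k$. In both cases
$p_a(\lambda)p_{-a}(\lambda+\delta^a)=-r_a(\lambda)$. Let $K_0=\CC(\mathfrak t)$,
and let $V_0$ be the $K_0$-vector space with basis $T(z)$, $z\in\ZZ_0^\Sigma$.

\begin{Proposition}\label{P:generic}
In either form, the formulas $\gamma T(z)=\gamma(\lambda+z)T(z)$ and
\begin{equation}\label{E:action}
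X_kT(z)=\sum_{a\in\pm\Sigma_k}\frac{p_a}{q_a}(\lambda+z)\,T(z+\delta^a)
 +c_k(\lambda+z)\,T(z)
\end{equation}
define a $K_0$-linear action of $U$ on $V_0$. The two forms differ by a rescaling
of the basis that fixes $T(0)$. The map $U\ot_\Gamma K_0\to V_0$ given by
$u\ot f\mapsto uT(0)f$ is injective.
\end{Proposition}
\begin{proof}
For $a\in\Sigma_k$ put $\rho_a=p_a/(q_au_a)$. Up to a constant factor,
$\rho_a^2$ equals $F(\lambda+\delta^a)/F(\lambda)$. Here $F$ is the product of the
positive roots and of the values of Euler's gamma function at $\chi+\half$, where
$\chi$ runs over the links in which the coordinate from the row not of the chosen
parity has sign $+$. Also $\rho_a$ has constant argument on deep tableaux, because
each linear factor involved has constant sign there. So the two sides of
\[
\rho_a(\lambda)\rho_{a'}(\lambda+\delta^a)
=\rho_{a'}(\lambda)\rho_a(\lambda+\delta^{a'})
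\]
have the same square and the same argument, and they are equal. Thus near a deep
tableau, \eqref{E:action} is obtained from Theorem \ref{T:GT} by rescaling the
basis. By Zariski density the relations of $U$ hold in $V_0$, and $\Gamma$ acts as
stated; this is the argument of \cite{DFO,Zad}. The ratios between the
coefficients of the two forms are rational and satisfy the same compatibility,
which gives the second claim.

Let $w\in W^{(k)}$ with $2\leq k\leq n$. In the form with the parity of $k$, the map
$T(z)f\mapsto T(wz)w(f)$ commutes with $U$, by inspection of the formulas.
Therefore the kernel of $U\ot_\Gamma K_0\to V_0$ is stable under the Galois group
of $K_0$ over $\Frac\Gamma$. By Galois descent it suffices to prove that
$uT(0)=0$ implies $u=0$ for $u\in U$. Translating $\lambda$, we see that such a $u$
kills $V_0$. A nonzero ideal of $U$ meets the center \cite[4.2.2]{Dix}, and the
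center acts faithfully on $V_0$. Hence $u=0$.
\end{proof}

The next lemma is what allows us to work in codimension one. Its first step is
close to the study of strongly regular elements in \cite{CE}.

\begin{Lemma}\label{L:reflexive}
Let $B$ be a noetherian normal domain that is flat over $\Gamma$. Then
$U\ot_\Gamma B$ is torsion free over $B$. If $y\in U\ot_\Gamma\Frac B$ and
$yJ\subset U\ot_\Gamma B$ for an ideal $J\subset B$ of height at least two, then
$y\in U\ot_\Gamma B$.
\end{Lemma}
\begin{proof}
We first show that the symbols of the generators of $\Gamma$ have independent
differentials outside a subset of codimension two in $\so(n,\CC)$. Let $\xi_k$ be
the upper left $k\times k$ corner of $\xi$. Suppose that each $\xi_k$ is regular and
has zero stabilizer in $\so(k-1,\CC)$. By Kostant's theorem the differentials of
the basic invariants of $\so(k,\CC)$ form a basis of the centralizer of $\xi_k$. In
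a linear relation among all the differentials, the nonzero contribution with the
largest $k$ would lie in $\so(k-1,\CC)$ and centralize $\xi_k$. This is impossible.

Irregular elements have codimension three, so it remains to examine the
stabilizers. Write $\xi_{k+1}=(\xi_k,e)$ with $e\in\CC^k$. If $\xi_k$ is regular
semisimple, the stabilizer is nonzero only when the components of $e$ in two
opposite weight spaces vanish, which is a condition of codimension two. At a
generic point of the discriminant, $\xi_k$ has a cyclic vector in $\CC^k$, and the
stabilizer is zero when $e$ is cyclic. This proves the claim. It follows that
$\gr\Gamma$ is the polynomial algebra on these symbols, and that coprime elements
of $\gr\Gamma$ remain coprime in $\gr U$.

Now let $B=\Gamma$. Since $\gr J$ has height at least two, there are $f,f'\in J$
with coprime symbols. From $(yf)f'=(yf')f$ we see that the symbol of $f$ divides
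that of $yf$. Subtracting an element of $U$ from $y$ we can lower the degree of
$yf$, so $y\in U$ by induction. Thus $U$ contains the reflexive hull of each of its
finitely generated right $\Gamma$-submodules, and it is a directed union of
finitely generated reflexive modules. Flat base change preserves this property,
which implies both assertions for general $B$.
\end{proof}

\subsection{The algebra of a block}
Let $R=\CC[[x_a\mid a\in\Sigma]]$, with maximal ideal $\n$ and fraction field $K$,
and let $Z=R^{\bW}$. Substituting $\lambda=v+x$ in $V_0$ we get a $U$-module
\[
V=\bigoplus_{\eta\in\Xi}V_\eta,\qquad V_\eta=K\,T(\eta),
\]
in which the coefficients of \eqref{E:action} are evaluated at $\eta+x$. Put
$V_o=\bigoplus_{\eta\in o}V_\eta$ and
$\E(V)=\bigoplus_{\eta,\eta'}\Hom_K(V_\eta,V_{\eta'})$. The projections onto
$V_\eta$ and $V_o$ are denoted by $1_\eta$ and $1_o$.

Choose $\eta\in o$ and put $B_o=R^{W_\eta}$. This is the completion of
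$\CC[\mathfrak t]^W$ at $\eta$, and it is flat over $\Gamma$ through
$\gamma\mapsto\gamma(\eta+x)$. We let $f\in B_o$ act on $V_{w\eta}$ by $w(f)$. This
extends the action of $\Gamma$ on $V_o$, and $Z\subset B_o$ acts by scalars. By
Proposition \ref{P:generic} and Lemma \ref{L:reflexive}, the map
\[
U\ot_\Gamma B_o\longrightarrow\Hom_K(V_o,V),\qquad u\ot f\longmapsto uf
\]
is injective. Let $\A\subset\E(V)$ be the sum over $o$ of the images. For finitely
many orbits $o_i$, the image of $\Gamma\ot Z$ in $\prod B_{o_i}$ is dense, and it is
closed because it is a submodule of a finite $Z$-module. Hence $\A$ is stable under
left multiplication by each $B_o$. It is therefore the algebra generated by the
$B_o$ and the $X_k1_o$. We will see in Proposition \ref{P:U-order} that each
$1_{o'}\A1_o$ is finite over $Z$.

\begin{Lemma}\label{L:DFO}
Every simple Gelfand-Tsetlin module lies in the block of some tableau. The simple
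modules $Y$ in the block of $v$ are the simple $\A$-modules with
$Y=\bigoplus_o1_oY$, and $1_oY=Y(\m_\eta)$ for $\eta\in o$.
\end{Lemma}
\begin{proof}
This is the correspondence of \cite[Theorem 17]{DFO}. If $\m_v$ kills a nonzero
vector of $Y$, then $Y$ is a quotient of
$U/U\m_v=\A1_{\bW v}\ot_{B_{\bW v}}\CC$, which lies in the block of $v$. If $Y$ is
simple and lies in this block, then the center of $U$ acts by scalars. So $B_o$ acts
on $Y(\m_\eta)$, with the variables of the $n$-th row acting by zero. This defines
an action of $U\ot_\Gamma B_o$, and it is compatible with products in $\A$, as one
sees by approximating power series by polynomials. Conversely, if $Y$ is a simple
$\A$-module then $1_oY$ is zero or simple over the finite $Z$-algebra $1_o\A1_o$. So
it is finite dimensional and killed by $Z\cap\n$. Then $Y$ is a Gelfand-Tsetlin
module whose $U$-submodules are $\A$-submodules.
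\end{proof}

\section{Reduction to $1$-singular tableaux}
We regard roots and links as elements of $R$ by writing $x$ for $\lambda$. The
letter $\p$ denotes a prime of $R$ of height one. Localizing at $\p=(\alpha)$
amounts to deforming $v$ to a $1$-singular tableau.

In the next definition $V=\bigoplus_{\eta\in\Xi}V_\eta$ is any sum of lines over
$K$. We assume that $\bW$ acts on $\E(V)$ by semilinear automorphisms with
$w(1_\eta)=1_{w\eta}$. A \emph{lift} of $w$ is a semilinear bijection of $V$ that
induces this automorphism by conjugation. Lifts exist and are unique up to
$K^\times$.

\begin{Definition}\label{D:order}
A \emph{tableau order} is a $\bW$-stable $R$-subalgebra
$\OO=\bigoplus1_{o'}\OO1_o$ of $\E(V)$ whose summands are finitely generated and
reflexive, and which has the following properties.
\begin{itemize}
\item[\rm(O1)] If $\p$ contains no element of $\Delta\cup\Psi$, then in some basis
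$e_\eta\in V_\eta$ the algebra $\OO_\p$ consists of all matrices in $\E(V)$ with
entries in $R_\p$. If $\p=(\chi)$ with $\chi\in\Psi$ the same holds, except that the
entry from $\eta$ to $\eta'$ is required to lie in $\p R_\p$ when
$\chi(\eta)<0<\chi(\eta')$.
\item[\rm(O2)] If $\p=(\alpha)$ with $\alpha\in\Delta$, and $s=s_\alpha$, then there
are a basis $e_\eta\in V_\eta$ and a lift of $s$ sending each $e_\eta$ to
$e_{s\eta}$, such that $\OO_\p$ is the stabilizer in $\E(V)$ of the $R_\p$-lattice
spanned by
\[
S(\eta)=\frac{e_\eta+e_{s\eta}}2,\qquad
A(\eta)=\frac{e_\eta-e_{s\eta}}{2\alpha}\qquad(\eta\in\Xi).
\]
\item[\rm(O3)] The group $\bW_\ev$ acts on $V$ by lifts.
\end{itemize}
\end{Definition}

The conditions for $\chi$ and $-\chi$ in (O1) differ by a rescaling of the basis.
The lattice in (O2) is the one introduced for $\gl(n,\CC)$ in \cite{Zad}.

We return to the $U$-module $V$. For $w\in\bW_\ev$ or $w\in\bW_\odd$, the map
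$T(\eta)f\mapsto T(w\eta)w(f)$ commutes with $U$ in the corresponding form. The only
$K$-linear endomorphisms of $V$ that commute with $U$ are scalars, since $\Gamma$
separates the lines $V_\eta$ and the coefficients $p_a/q_a$ are nonzero. So
conjugation by these maps defines an action of $\bW$ on $\E(V)$. It fixes $\A$
pointwise and satisfies (O3).

\begin{Proposition}\label{P:U-order}
The algebra $\OO=\bigcap_\p R_\p\A$ is a tableau order, and $\OO^{\bW}=\A$.
\end{Proposition}
\begin{proof}
Suppose that $\eta\neq\eta'$ and $\gamma(\eta+x)\equiv\gamma(\eta'+x)$ modulo $\p$
for all $\gamma\in\Gamma$. Then $w\eta=\eta'$ and $wx\equiv x$ for some
$w\in W\times W^{(n)}$. Since $\p$ has height one, $w$ is a reflection, so
$\p=(\alpha)$ and $\eta'=s_\alpha\eta$ for some $\alpha\in\Delta$. By the Chinese
remainder theorem, $R_\p\A$ contains $1_\eta$ if $\p$ contains no element of
$\Delta$. If $\p=(\alpha)$, it contains the projection onto
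$V_\eta+V_{s_\alpha\eta}$.

Assume first that $\p$ contains no element of $\Delta$. No denominator in
\eqref{E:action} lies in $\p$. The coefficient of a step $\eta\to\eta+\delta^a$ is a
unit of $R_\p$, with one exception: for one of the two signs of $\chi$, it has a
simple zero when $\p=(\chi)$ and the step takes $\chi$ from $-\half$ to $\half$. The
entries of $R_\p\A$ are spanned by products of coefficients along paths. Both sides
of $\chi=0$ are connected, so (O1) holds for $R_\p\A$.

Now let $\p=(\alpha)$, with $\alpha\in\Delta$ in row $k$. We use the form with the
parity of $k$, the basis $e_\eta=T(\eta)$, and the lift
$T(\eta)f\mapsto T(s\eta)s(f)$. Let $\V$ be the lattice in (O2). It is spanned by
the vectors fixed by the lift whose coefficients have at most simple poles along
$\p$. All the $p_a(\eta+x)$ are units of $R_\p$. The vector $X_jT(\eta)$ has no pole
along $\p$ unless $j=k$ and one of the following holds.
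\begin{enumerate}
\item[(i)] $\alpha(\eta)=0$. The coefficients of the steps $\delta^a$ with
$\alpha(\delta^a)\neq0$ have simple poles.
\item[(ii)] $\alpha=\pm2\lambda_a$ and $\eta_a=-\half$ for some $a\in\pm\Sigma_k$.
Then $\eta+\delta^a=s\eta$. The functions $p_a/q_a$ and $c_k$ have opposite nonzero
residues along $\lambda_a=-\half$. Hence $X_kT(\eta)=fA(\eta)+y$, where $f$ is a unit
and $y$ has no poles.
\end{enumerate}
It follows that $X_jS(\eta)$ and $X_jA(\eta)$ have at most simple poles. Indeed
$A(\eta)=0$ in case (i), and in case (ii) $f-s(f)$ is divisible by $\alpha$. These
vectors are fixed by the lift, so they lie in $\V$. The algebras $B_o$ preserve $\V$
for the same reason. Thus $R_\p\A$ preserves $\V$.

We claim that $\V/\p\V$ is absolutely simple. If $s\eta\neq\eta$ then
$\Omega_k(\eta+x)-\Omega_k(s\eta+x)$ is a nonzero constant times $\alpha$. So
$\Omega_k-\Omega_k(\eta+x)$ sends $A(\eta)$ to a nonzero multiple of $S(\eta)$ modulo
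$\p$. Using the projections, we see that a nonzero submodule is spanned by some of
the $S(\eta)$ and $A(\eta)$, and that it contains $S(\eta)$ whenever it contains a
nonzero $A(\eta)$. Two distinct tableaux in $X_jT(\eta)$ are exchanged by $s$ only in
cases (i) and (ii). Applying the $X_j$ and projecting, we can therefore pass
\begin{itemize}
\item from $S(\eta)$ to $S(\eta+\delta^a)$, if $\alpha(\eta)>0$ and
$\alpha(\eta+\delta^a)\geq0$;
\item from $A(\eta)$ to $A(\eta+\delta^a)$, if $\alpha(\eta)>0$ and
$\alpha(\eta+\delta^a)>0$;
\item from $S(\eta)$ to $A(\eta+\delta^a)$ in case (i), if $\alpha(\delta^a)>0$, and
from $S(\eta)$ to $A(\eta)$ in case (ii).
\end{itemize}
At least one of the cases (i) and (ii) occurs in $\Xi$, and the set $\alpha>0$ is
connected. So the submodule is everything. The argument is valid over any extension
of the residue field, which proves the claim. By the density theorem and Nakayama's
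lemma, $R_\p\A$ is the whole stabilizer of $\V$.

Each $1_{o'}R_\p\A1_o$ is now known to be a lattice. For all but finitely many $\p$
it is the standard lattice in the basis $T(\eta)$. Hence $1_{o'}\OO1_o$ is finitely
generated and reflexive, and $\OO_\p=R_\p\A$. So $\OO$ is a tableau order.

Clearly $\A\subset\OO^{\bW}$. Let $y\in\OO^{\bW}1_o$, and let $\mathfrak q$ be a
prime of $Z$ of height one. Since $y\in R_\p\A$ for all $\p$ over $\mathfrak q$, there
is $z\in Z\setminus\mathfrak q$ with $zy=\sum f_iy_i$, where $f_i\in R$ and
$y_i\in\A1_o$. Averaging over $\bW$ we may take $f_i\in Z$, so $zy\in\A1_o$. Thus the
ideal of elements of $B_o$ that multiply $y$ into $\A1_o=U\ot_\Gamma B_o$ has height
at least two. By Lemma \ref{L:reflexive}, $y\in\A$.
\end{proof}

Reflexive orders that are isomorphic at every $\p$ need not be isomorphic. The action
of $\bW$ removes the obstruction.

\begin{Theorem}\label{T:rigid}
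Let $\OO\subset\E(V)$ and $\OO'\subset\E(V')$ be tableau orders. There are linear
isomorphisms $d_\eta\colon V'_\eta\to V_\eta$ such that conjugation by $(d_\eta)$ is
$\bW$-equivariant and carries $\OO'$ onto $\OO$.
\end{Theorem}
\begin{proof}
Put $D_\eta=\Hom_K(V'_\eta,V_\eta)$ and $D=\bigoplus D_\eta$. A lift of $w$ to $V$
and a lift to $V'$ give a semilinear bijection of $D$, which we also call a lift.

\emph{Step 1: lines.} By (O1) and (O2), for each $\p$ some family of nonzero
$d_\eta\in D_\eta$ carries $\OO'_\p$ onto $\OO_\p$. The $R$-module
$J(\eta',\eta)=\OO\cap\Hom_K(V_\eta,V_{\eta'})$ is reflexive of rank one, hence free.
Define $J'$ in the same way. Fix $\eta_0$ and a free submodule
$\D_{\eta_0}\subset D_{\eta_0}$ of rank one, and define $\D_\eta\subset D_\eta$ by
$\D_\eta J'(\eta,\eta_0)=J(\eta,\eta_0)\D_{\eta_0}$. Every family that carries
$\OO'_\p$ onto $\OO_\p$ is a scalar multiple of a family of generators of the
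$(\D_\eta)_\p$. This property determines $\D=\bigoplus\D_\eta$ up to $K^\times$. We
call a family of generators of the $(\D_\eta)_\p$ \emph{good at $\p$} if it carries
$\OO'_\p$ onto $\OO_\p$. If $\p$ contains no element of $\Delta$, all families of
generators are good, by (O1).

\emph{Step 2: an extension of $\bW$.} Any lift takes $\D$ to a scalar multiple of
itself. So the lifts that preserve $\D$ form an extension $\widetilde W$ of $\bW$ by
$R^\times$. Its quotient $\overline W$ by $1+\n$ is a central extension of $\bW$ by
$\CC^\times$. By (O3), $\bW_\ev$ acts on $D$ by lifts. Its effect on $\D$ is a
$1$-cocycle with values in $K^\times/R^\times$. This is a permutation module, so its
first cohomology vanishes. After rescaling $\D$, we may therefore assume that
$\widetilde W$ splits over $\bW_\ev$.

\emph{Step 3: reflections.} Let $\p=(\alpha)$ and $s=s_\alpha$. The bases in (O2)
give, after multiplication by a scalar, a family $d^\p$ that is good at $\p$ and a lift
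$\theta$ of $s$ with $\theta d^\p_\eta=d^\p_{s\eta}$. A diagonal matrix of units
$f_\eta$ normalizes $\OO_\p$ if and only if it preserves the lattice in (O2), that is,
if $f_\eta\equiv f_{s\eta}$ modulo $\p$. Since $s$ acts trivially on $R/\p$, the lift
$\theta$ has the following property:
\begin{equation}\label{E:good}
\text{a family $d$ of generators is good at $\p$}\iff
\theta d_\eta\equiv d_{s\eta}\bmod\p\ \text{ for all }\eta.
\end{equation}
Now $R^\times=\CC^\times\times(1+\n)$, and $1+\n$ is uniquely divisible, so
$H^2(\langle s\rangle,R^\times)=0$. Hence $s$ has a preimage
$\tilde s\in\widetilde W$ of order two. Write $\tilde s=f\theta$ with
$f\in R_\p^\times$. Then $fs(f)=1$, so $f\equiv\pm1$ modulo $\p$. Changing the sign of
$\tilde s$ if necessary, we get that $\tilde s$ satisfies \eqref{E:good}. This
property determines an element of $\widetilde W$ up to a factor in $1+\p$. So the
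image $\bar s$ of $\tilde s$ in $\overline W$ is canonical.

\emph{Step 4: splitting.} A preimage of $w$ in $\widetilde W$ takes families good at
$\p$ to families good at $w\p$. Hence $\bar s^2=1$ and
$\bar w\bar s\bar w^{-1}=\overline{wsw^{-1}}$ for every $\bar w\in\overline W$ over
$w$. These relations imply the Coxeter relations. So the $\bar s$ generate a normal
subgroup of $\overline W$ that maps isomorphically onto $\bW^\circ$. The quotient by it
is a central extension of $\bW/\bW^\circ$ by $\CC^\times$. The group $\bW/\bW^\circ$
is generated by elements of $\bW_\ev$ from different rows, and by Step 2 these have
commuting preimages. The extension is therefore abelian, and it splits.

We obtain a section $\bW\to\overline W$ with $s\mapsto\bar s$. It lifts to a section
$\bW\to\widetilde W$, because $H^2(\bW,1+\n)=0$. The image of $s$ is $f\tilde s$ with
$f\in1+\n$ and $fs(f)=1$. Thus $f\equiv1$ modulo $\p$, and this image again satisfies
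\eqref{E:good}.

We now have an action of $\bW$ on $\D$. By \eqref{E:good}, a reflection that fixes
$\eta$ acts trivially on $\D_\eta/\n\D_\eta$. Since $W_\eta$ is generated by
reflections, averaging gives a $W_\eta$-invariant generator of $\D_\eta$. Transporting
these generators along orbits we get a $\bW$-invariant family $d$. It is good at every
$\p$ by Step 1 and \eqref{E:good}. By reflexivity it carries $\OO'$ onto $\OO$, and
conjugation by it is equivariant.
\end{proof}

\section{The construction of holonomic modules}
Let $\W$ be the Weyl algebra of $M$, and put $Q_L=\W/\W L$ for a Lagrangian $L$. For
$\xi\in\operatorname{Lie}G$ let $\mu_0(\xi)\in\W$ be the symmetrized quadratic element
with $[\mu_0(\xi),m]=\xi m$ for $m\in M$. If $\xi$ preserves $L$, then $\mu_0(\xi)$
acts on the generator of $Q_L$ by $-\half\tr(\xi|L)$.

Write $E_k(\zeta)$ for the eigenspaces of $g$. Then $M$ is the sum of the spaces
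$E_k(\zeta)\ot E_{k+1}(-\zeta^{-1})$. The part of $M$ with $\zeta\neq\pm1$ has a
$G$-stable Lagrangian $L''$, obtained by choosing one element of each pair
$\{\zeta,\zeta^{-1}\}$. In each summand with $\zeta=\pm1$, tensor the orthogonal factor
with a $\TT$-stable Lagrangian of the symplectic factor. Together with $L''$ this gives
a Lagrangian $L^\ev\subset M$. It is stable under the subgroup $G^\ev$ generated by
$\TT$ and the factors of $G$ in even rows. We set
\[
\mu(\xi)=\mu_0(\xi)+\half\tr(\xi|L'').
\]
For a subgroup $H\subset G$, a \emph{$(\W,H)$-module} is a $\W$-module with a compatible
algebraic action of $H$ whose differential is $\mu$. The orthogonal factors have even
dimension, so the weight of the generator of $Q_{L^\ev}$ is a character of $G^\ev$. Thus
$Q_{L^\ev}$ is a $(\W,G^\ev)$-module. For any other $\TT$-stable Lagrangian $L$ the
weight changes by a sum of links, so it is still integral. Hence $Q_L$ is a
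$(\W,H)$-module for every connected $H\supset\TT$ that preserves $L$.

We use the equivariant derived category of the pair $(\W,H)$ in the sense of
\cite{BL2}. It does not depend on a polarization. If $H$ is $G^\ev$ or a connected
subgroup containing $\TT$, an $H$-stable polarization $M=L\oplus L^*$ identifies it with
the equivariant derived category of $D$-modules on $N=L^*$ \cite{BL1,BL2}. Under this
identification $Q_L$ is the delta module at the origin. The groups $\Ext^*_\TT$ in the
$\TT$-equivariant category are graded modules over
$\sS=H^*_\TT(\mathrm{pt})=\CC[x]\subset R$. If both arguments are $H$-equivariant, then
$N_H(\TT)/\TT$ acts semilinearly on these groups, compatibly with composition.

\begin{Definition}
For $\eta\in\Xi$ let $\mathcal X_\eta=G/P_\eta$. Let $\F_\eta$ be the $G$-equivariant
$D_{\mathcal X_\eta}\boxtimes\W$-module induced from the $(\W,P_\eta)$-module
$Q_{L_\eta}$. We define $\I_\eta$ as its direct image along $\mathcal X_\eta$, that is,
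its de Rham complex centered in degree zero. We write $\Irr(v)$ for the set of
isomorphism classes of simple $(\W,G)$-modules that occur in some $H^j(\I_\eta)$.
\end{Definition}

These objects depend only on the orbit $o=\bW\eta$, and we also write $\mathcal X_o$ and
$\I_o$. The $\TT$-fixed points of $\mathcal X_o$ are indexed by the $\zeta\in o$; at the
point $\zeta$ the stabilizer is $P_\zeta$ and the fiber of $\F_\eta$ is $Q_{L_\zeta}$.
There are only finitely many pairs $(P_\eta,L_\eta)$.

We need the following theorem of Mochizuki \cite[Theorem 19.4.2]{Moc}. Let $\pi$ be a
projective morphism of smooth complex varieties and $\F$ a semisimple algebraic holonomic
$D$-module. Then each $H^j(\pi_*\F)$ is semisimple, and the $j$-th power of a relatively
ample class gives an isomorphism $H^{-j}(\pi_*\F)\to H^j(\pi_*\F)$. (The open case follows
from the proper one by compactifying and taking the minimal extension.)

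\begin{Lemma}\label{L:decomposition}
The $(\W,G)$-modules $H^j(\I_o)$ are holonomic and semisimple, and they satisfy the hard
Lefschetz theorem for any ample class on $\mathcal X_o$. In the $\TT$-equivariant category,
$\I_o\cong\bigoplus_jH^j(\I_o)[-j]$.
\end{Lemma}
\begin{proof}
Choose a $\TT$-stable polarization. Let $C$ be a translate of the big cell of
$\mathcal X_o$. A section $C\to G$ defines an automorphism of the Weyl algebra
$D(C)\ot\W$, which identifies $\F_\eta|_C$ with $\CC[C]\ot Q_{L_\eta}$. So $\F_\eta$ is
holonomic, and simple over each component of $\mathcal X_o$. We apply Mochizuki's theorem
to $\mathcal X_o\times N\to N$. Every $\W$-submodule of a $(\W,G)$-module is
$G^\circ$-stable, so semisimplicity over $(\W,G)$ follows by averaging over $G/G^\circ$.
The splitting follows from Deligne's criterion \cite{Del}, applied to a $\TT$-equivariant
ample class.
\end{proof}

In particular $\Irr(v)$ is finite. For $\eta,\zeta\in\Xi$ put
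\[
d(\eta,\zeta)=\#\{\chi\in\Psi\mid\chi(\eta)>0>\chi(\zeta)\},\qquad
\ell(\eta,\zeta)=\#\{\alpha\in\Delta\mid\alpha(\eta)\geq0>\alpha(\zeta)\}.
\]

\begin{Lemma}\label{L:free}
The $\sS$-module $\Ext_\TT^*(\I_o,\I_{o'})$ is free of finite rank. It has a filtration
indexed by the $G$-orbits in $\mathcal X_o\times\mathcal X_{o'}$. The orbit $C$ of
$(\eta,\zeta)$ contributes $H^*_\TT(C)$, shifted to begin in degree
\[
\dim\mathcal X_o+\dim\mathcal X_{o'}-2\dim C+d(\eta,\zeta).
\]
If a Lagrangian $L$ is stable under a Borel subgroup containing $\TT$, then
$\Ext^*_\TT(Q_L,\I_o)$ is also free of finite rank.
\end{Lemma}
\begin{proof}
A Koszul complex shows that $\Ext^*_\W(Q_L,Q_{L'})$ is one-dimensional and lies in degree
$\dim L/(L\cap L')$. For $L_\eta$ and $L_\zeta$ this degree is $d(\eta,\zeta)$. By duality
and base change, $\Ext^*_\TT(\I_o,\I_{o'})$ is the equivariant cohomology of a holonomic
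complex on $\mathcal X_o\times\mathcal X_{o'}$. This complex is the derived tensor product
over $\W$ of the dual of $\F_\eta$ with $\F_\zeta$, so it is $G$-equivariant. Its
$!$-fibers are the one-dimensional spaces above, shifted up by
$\dim\mathcal X_o+\dim\mathcal X_{o'}$. The stabilizer $P_\eta\cap P_\zeta$ is connected.
So the $!$-restriction of the complex to $C$ is a shifted constant sheaf, and its
cohomology is as stated.

Each $H^*_\TT(C)$ is free and lies in even degrees, since the components of $C$ are affine
bundles over partial flag varieties. It remains to see that the parity of $d(\eta,\zeta)$
does not change as $\zeta$ runs over $o'$; then all the long exact sequences break into
short ones. The number $(-1)^{d(\eta,\zeta)}$ is the sign of the product of the weights of
$L_\eta$, evaluated at $\zeta$. Up to a fixed sign, this product is the product of the
weights of $L^\ev$. The latter is $\bW$-invariant: it is the product of the weights of
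$L''$ and of the differences $\lambda_b^2-\lambda_a^2$ coming from the eigenvalues $\pm1$
of $g$. This proves the first part. The second is proved in the same way, using the orbits
of the Borel subgroup on $\mathcal X_o$.
\end{proof}

Let $E=\bigoplus_{o,o'}\Ext^*_\TT(\I_o,\I_{o'})$, a graded algebra with an action of $\bW$.
For a $\TT$-stable Lagrangian $L$ we have the $E$-module
$\Phi_L=\bigoplus_o\Ext^*_\TT(Q_L,\I_o)$. Put $V'=K\ot_\sS\Phi_{L_v}$.

\begin{Proposition}\label{P:E-order}
We have $K\ot_\sS E=\E(V')$, and $R\ot_\sS E$ is a tableau order. A class in
$H^*_\TT(\mathcal X_o)$ acts on $V'_o$ as the diagonal matrix of its restrictions to the
fixed points.
\end{Proposition}
\begin{proof}
Once the elements of $\Delta$ are inverted, the localization theorem on $\mathcal X_o$
identifies $\I_o$ with a sum of shifts of the $Q_{L_\eta}$, for $\eta\in o$. The
projections $1_\eta$ are the idempotents of the localization of $H^*_\TT(\mathcal X_o)$,
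so $w(1_\eta)=1_{w\eta}$.

Each $\Ext^*_\TT(Q_L,Q_{L'})$ is free of rank one, with a generator $\varphi(L',L)$.
Suppose that $M$ has only the weights $\pm\chi$. The two modules are then the delta module
and the structure sheaf of a line, and the composition of the two generators between them
is the Euler class $\pm\chi$. By the K\"unneth formula, in general
\[
\varphi(L_3,L_2)\,\varphi(L_2,L_1)=c\cdot\Bigl(\prod\chi\Bigr)\varphi(L_3,L_1),
\qquad c\in\CC^\times,
\]
where $\chi$ runs over the weights of $L_2$ that occur neither in $L_1$ nor in $L_3$. It
follows that $K\ot E=\E(V')$, that $K\ot\Phi_L\cong V'$ for every $L$, and that (O1)
holds. For the last point, when $\p=(\chi)$, apply the $\varphi(L_\eta,L_{\eta_0})$ to a
vector of $V'_{\eta_0}$ with $\chi(\eta_0)>0$ to get the basis. The summands of $R\ot E$
are reflexive by Lemma \ref{L:free}. The group $\bW_\ev=N_{G^\ev}(\TT)/\TT$ acts on
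$\Phi_{L^\ev}$, which gives (O3).

Let $\p=(\alpha)$. Let $\TT'$ be the identity component of the kernel of $\alpha$, and let
$G_\alpha$ be its centralizer in $G^\circ$. No weight of $M$ vanishes on $\TT'$. So a
generic cocharacter of $\TT'$ defines a $G_\alpha$-stable polarization $M=L\oplus L^*$,
with $L$ stable under a Borel subgroup. The ring $H^*_\TT(N\setminus\{0\})$ is killed by a
product of links, which is invertible at $\p$. Hence after localizing at $\p$ we may
replace each $\I_o$ by its $!$-restriction to the origin. The equivariant cohomology of
this restriction is $1_o\Phi_L$, which is free. Therefore
$(1_{o'}E1_o)_\p=\Hom(1_o\Phi_L,1_{o'}\Phi_L)_\p$.

Next we localize on $\mathcal X_o$. The components of $\mathcal X_o^{\TT'}$ are
$G_\alpha$-orbits. They are the points $\eta$ with $s\eta=\eta$, and projective lines
joining $\eta$ to $s\eta\neq\eta$. On each component $C$, the $!$-restriction of
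$\F_\eta$ to $C\times\{0\}$ is $G_\alpha$-equivariant with one-dimensional fibers. The
stabilizers are connected, so it is a shifted constant sheaf. Thus
$(\Phi_L)_\p\cong\bigoplus_CH^*_\TT(C)_\p$, compatibly with the action of $s$. Let $e_\eta$
be the class of the fixed point $\eta$ in its component, so that $se_\eta=e_{s\eta}$. On a
line, with a suitable sign of $\alpha$, the restrictions to the two fixed points are
$e_\eta=(\alpha,0)$ and $e_{s\eta}=(0,-\alpha)$. Then $2A(\eta)=(1,1)$ and
$2S(\eta)=(\alpha,-\alpha)$, and these form a basis of $H^*_\TT(\mathbb P^1)$. This proves
(O2).
\end{proof}

\section{The characters of simple Gelfand-Tsetlin modules}
Propositions \ref{P:U-order} and \ref{P:E-order} and Theorem \ref{T:rigid} give the
following description of the block.

\begin{Theorem}\label{T:iso}
There is an isomorphism $V'\cong V$ that respects the lines indexed by $\Xi$ and identifies
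$\A$ with $(R\ot_\sS E)^{\bW}$.
\end{Theorem}

We can now prove the character formula. For $\LL\in\Irr(v)$ put
\[
Y^j_{\LL,o}=\Hom_{(\W,G)}(\LL,H^j(\I_o)),\qquad Y_\LL=\bigoplus_{o,j}Y^j_{\LL,o}.
\]

\begin{Theorem}\label{T:main}
Each $Y_\LL$ is a simple Gelfand-Tsetlin module over $\so(n,\CC)$, and $\LL\mapsto Y_\LL$ is
a bijection from $\Irr(v)$ to the isomorphism classes of simple modules in the block of $v$.
For every $\eta\in\Xi$,
\[
m_{Y_\LL}(\eta;t)=\sum_{j\in\ZZ}\,[H^j(\I_\eta):\LL]\,t^j .
\]
In particular $\dim Y_\LL(\m_\eta)=\sum_j[H^j(\I_\eta):\LL]$.
\end{Theorem}
\begin{proof}
Passing to cohomology gives a homomorphism
\[
h\colon R\ot_\sS E\longrightarrow
\bigoplus_{o,o',j,j'}\Hom_\W\bigl(H^j(\I_o),H^{j'}(\I_{o'})\bigr),
\]
which kills $\n$. It is surjective by the splitting in Lemma \ref{L:decomposition}. In terms
of that splitting, its kernel consists of the extensions of positive degree between the
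modules $H^j(\I_o)$. A product of $r$ such elements of $1_oE1_o$ has degree at least
$r-2\dim\mathcal X_o$. So the kernel of $h$ on $R\ot1_oE1_o$ is topologically nilpotent.

The map $h$ is $N_G(\TT)$-equivariant. On the target $G^\circ$ acts trivially, because its
Lie algebra acts through $\W$, and $N_G(\TT)$ surjects onto $G/G^\circ$. Taking invariants
and using Theorem \ref{T:iso} and semisimplicity, we get a surjection
\[
h\colon\A\longrightarrow\bigoplus_{\LL\in\Irr(v)}\ \bigoplus_{o,o',j,j'}
\Hom_\CC\bigl(Y^j_{\LL,o},Y^{j'}_{\LL,o'}\bigr).
\]
Its kernel $\mathcal J$ meets each $1_o\A1_o$ inside the Jacobson radical. If $Y$ is a simple
$\A$-module and $1_oY\neq0$, then the submodule $\mathcal J1_oY$ has zero $o$-component, so it
vanishes. Thus $\mathcal J$ kills every simple module, and the simple $\A$-modules are exactly
the $Y_\LL$. Lemma \ref{L:DFO} now gives the bijection, together with
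$Y_\LL(\m_\eta)=\bigoplus_jY^j_{\LL,o}$ for $\eta\in o$.

It remains to compute the action of $\Omega$. Let $(\ ,\ )$ be the standard bilinear form on
the rows $k<n$. The element $\Omega1_o$ is the diagonal matrix with entries
\[
\Omega(\zeta+x)=\Omega(\eta)+2(\zeta,x)+(x,x),\qquad\zeta\in o.
\]
The last term is a scalar in $\n$, and $h$ kills it. The linear form $(\eta,x)$ is
$W_\eta$-invariant, so it defines a class $\omega\in H^2_G(\mathcal X_o)$ whose restriction to
the fixed point $\zeta$ is $(\zeta,x)$. By Proposition \ref{P:E-order},
$\Omega-\Omega(\eta)$ acts on $Y_\LL(\m_\eta)$ as $2\omega$. The value of $(\eta,x)$ on the
coroot of $\alpha\in\Delta$ is $\alpha(\eta)$ or $\alpha(\eta)/2$. It is rational, and it is
positive on the roots of the unipotent radical of $P_\eta$. So, up to sign, the image of
$\omega$ in $H^2(\mathcal X_o)$ is a rational ample class. By Lemma \ref{L:decomposition},
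$\omega^j\colon Y^{-j}_{\LL,o}\to Y^j_{\LL,o}$ is bijective for all $j\geq0$. Hence the space
decomposes into Jordan blocks, and a block of size $r$ occupies the degrees
$1-r,3-r,\dots,r-1$.
\end{proof}

The inverse problem of decomposing a module of tableaux has an answer of the same kind. In a
polarization containing $L_v$, the groups $\Ext^j_\W(Q_{L_v},\LL)$ are the cohomology of the
$!$-fiber of the $D$-module $\LL$ at the origin.

\begin{Theorem}\label{T:stalks}
The generic module $V$ contains a $U$-stable $R$-submodule $V_R=\bigoplus_o(V_R\cap V_o)$,
with each $V_R\cap V_o$ free of rank $|o|$, such that $V(T(v))=V_R/\n V_R$ is a
Gelfand-Tsetlin module of finite length and
\[
[V(T(v)):Y_\LL]=\sum_j\dim\Ext^j_\W(Q_{L_v},\LL)\qquad\text{for all }\LL\in\Irr(v).
\]
\end{Theorem}
\begin{proof}
Take $V_R=R\ot_\sS\Phi_{L_v}$. It is a lattice in $V$ stable under $\A$, by Lemma
\ref{L:free} and Theorem \ref{T:iso}. By Lemma \ref{L:decomposition},
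\[
\Phi_{L_v}\cong\bigoplus_\LL Y_\LL\ot\Ext^*_\TT(Q_{L_v},\LL).
\]
Each $\Ext^*_\TT(Q_{L_v},\LL)$ is a graded summand of a free module, hence free. Its quotient
by the augmentation ideal is therefore $\Ext^*_\W(Q_{L_v},\LL)$. Filter $V_R/\n V_R$ by the
degree in this second factor. The algebra $\A$ preserves the filtration and acts on the
associated graded module through $h$. So the associated graded module is
$\bigoplus_\LL Y_\LL\ot\Ext^*_\W(Q_{L_v},\LL)$.
\end{proof}

We close with an explicit consequence for the action of the Gelfand-Tsetlin subalgebra.

\begin{Corollary}\label{C:jordan}
For $\eta\in\Xi$ let $b$ be the maximum of $\ell(\eta,\zeta)-\half d(\eta,\zeta)$ over
$\zeta\in\bW\eta$. The largest Jordan block of $\Omega$ on $Y(\m_\eta)$, as $Y$ runs over all
simple Gelfand-Tsetlin modules, has size exactly $b+1$. If $\nu_Y$ is the number of blocks of
this size in $Y(\m_\eta)$, then $\sum_Y\nu_Y^2$ is the number of $W_\eta$-orbits in $\bW\eta$
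on which the maximum is attained.
\end{Corollary}
\begin{proof}
Let $o=\bW\eta$, and let $j$ be the largest degree with $H^j(\I_o)\neq0$. By Theorem
\ref{T:main} the largest block has size $j+1$. By Lemma \ref{L:decomposition} the lowest
degree part of $1_oE1_o$ is $\Hom_\W(H^j(\I_o),H^{-j}(\I_o))$, in degree $-2j$, and its
$\bW$-invariants have dimension $\sum_Y\nu_Y^2$.

The $G$-orbits in $\mathcal X_o\times\mathcal X_o$ correspond to the $W_\eta$-orbits in $o$.
The orbit of $(\eta,\zeta)$ has dimension $\dim\mathcal X_o+\ell(\eta,\zeta)$. By Lemma
\ref{L:free} its contribution begins in degree $d(\eta,\zeta)-2\ell(\eta,\zeta)$, so $j=b$.
In that degree the contribution has one line for each component of the orbit. The group
$G/G^\circ$ permutes these components simply transitively, so each orbit attaining the maximum
contributes one invariant.
\end{proof}

As an example take $n=4$, with $v_{2,1}\in\ZZ$, $v_{3,1}\in\half+\ZZ$ and no integer in the
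top row. Then $G$ is the product of $SO_2\times SL_2$ and a torus, and $M=\CC^2\ot\CC^2$.
Write $(m,l)$ for the lower two rows of $\eta$, with $l>0$. If $\pm m>l$, then $L_\eta$ is one
of two $G$-stable Lagrangians $L^\pm$, and $\I_\eta=Q_{L^\pm}\ot H^*(\mathbb P^1)[1]$. If
$|m|<l$, Corollary \ref{C:jordan} shows that $\I_\eta$ is a sum of two simple modules. They
are $Q_{L^+}$ and $Q_{L^-}$, since Lemma \ref{L:free} gives nonzero morphisms of degree $-1$
to $\I_\eta$ from both of the previous complexes. The block therefore has two simple modules
$Y_\pm$. The graded multiplicity of $(m,l)$ in $Y_\pm$ is $t+t^{-1}$ for $\pm m>l$, it is $1$
for $|m|<l$, and it is $0$ for $\mp m>l$.

\end{document}
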